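\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\Z}{\mathbf Z}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Convergent random walks and exotic return probabilities on relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a relatively hyperbolic group with an amenable peripheral subgroup $P$ of
at least quintic growth has Cayley graphs whose return probabilities, once the exponential
factor is removed, decay like those of $P$. This determines exactly which lattices in rank one
Lie groups obey the $n^{-3/2}$ law for all finitely supported symmetric random walks.
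\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated group, and $\mu$ a symmetric probability measure whose
support generates $\Gamma$. Until further notice this support is finite. The associated random
walk is back at the identity $e$ at time $2n$ with probability $\mu^{2n}(e)$, where powers are
convolution powers. This probability has an exponential rate
$\rho=\lim\mu^{2n}(e)^{1/2n}$, the {\it spectral radius}, and the local limit problem asks
for the size of the remaining factor $\rho^{-2n}\mu^{2n}(e)$.

In negative curvature one expects this factor to be of order $n^{-3/2}$. Bougerol
\cite{Bougerol} found this exponent for absolutely continuous measures on simple Lie groups of
rank one. It was obtained by Lalley \cite{Lalley} for free groups, by Gou\"ezel and Lalley
\cite{GL} for cocompact Fuchsian groups, and by Gou\"ezel \cite{Gouezel} for all non-elementary
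hyperbolic groups, hence for all uniform lattices in rank one.

Cartwright \cite{Cartwright}, disproving a conjecture of Gerl, showed that on $\Z^d*\Z^d$ with
$d\ge5$ the factor can be either $n^{-3/2}$ or $n^{-d/2}$, depending on the measure. Free products
were studied further by Candellero and Gilch \cite{CG}, and by Dussaule, Peign\'e and Tapie
\cite{DPT2}. These works rely on exact functional equations for the Green function, which come
from the cut points of the Cayley graph.

For a general relatively hyperbolic group, the known results are stated in terms of two
properties of the walk. It is {\it spectrally degenerate} along a peripheral subgroup $P$ if the
first return kernel to $P$ for the weights $\mu/\rho$ has spectral radius $1$. It is
{\it convergent} if $\sum n\rho^{-n}\mu^n(e)<\infty$, and {\it divergent} otherwise.
Dussaule \cite{Dussaule} proved the $n^{-3/2}$ law for walks which are degenerate along no
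peripheral subgroup. Dussaule, Peign\'e and Tapie \cite{DPT1} proved a law in $n^{-d/2}$ for
convergent walks, when the peripheral subgroups are virtually abelian. Finally, degeneracy cannot
occur along a subgroup of polynomial growth of degree at most $4$ (Dussaule--Gekhtman \cite{DG},
Dor-On--Dussaule--Gekhtman \cite{DDG}).

This leaves open whether degenerate or convergent walks exist on the other groups. Dussaule and
Gekhtman \cite[\S1.2]{DG} suggest that degenerate walks might exist whenever the peripheral
subgroups are virtually abelian of large enough rank, and the construction of convergent walks on
such groups is left aside in \cite[\S1.2]{DPT1}. To our knowledge, all examples so far come from
free product constructions, and none was known on a lattice in a rank one Lie group.

We solve this existence problem, with the optimal threshold and for all amenable peripheral
subgroups. The examples can be taken to be simple random walks, and we compute their return
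probabilities.

Write $f\asymp g$ if $f/g$ lies between two positive constants, and $f\simeq g$ if there is an
integer $C\geq 1$ with $f(Cn)\le Cg(n)$ and $g(Cn)\le Cf(n)$ for all $n\ge1$. For a finitely
generated group $P$, let $\Phi_P(n)$ be the return probability at time $2n$ of a simple random walk
on $P$; up to $\simeq$ it does not depend on the generating set \cite{PSC}. We say that $P$ is
{\it small} if it has polynomial growth of degree at most $4$. Our main result holds for
{\it hyperbolically embedded} subgroups (see paragraph \ref{s21}), a class which contains the
peripheral subgroups of relatively hyperbolic groups.

\medskip\noindent
{\bf Theorem \ref{main}:} {\it Let $\Gamma$ be a finitely generated group, and $P\ne\Gamma$ an
amenable hyperbolically embedded subgroup which is not small. Add to any finite symmetric
generating set of $\Gamma$ the non-trivial elements of a sufficiently large ball of $P$. Then the
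uniform measure $\mu$ on the resulting set is convergent, it is spectrally degenerate along $P$,
and
$$\rho^{-2n}\mu^{2n}(e)\simeq\Phi_P(n).$$}

The factor is thus of order $n^{-d/2}$ if $P$ has polynomial growth of degree $d\ge5$. It is
$\simeq\exp(-n^{1/3})$ if $P$ is polycyclic of exponential growth (see \cite[\S15]{Woess}).

Together with the results recalled above, this gives a characterization (Corollary
\ref{dichotomy}): a non-elementary group which is hyperbolic relative to amenable subgroups obeys
the $n^{-3/2}$ law for every $\mu$ if and only if all its peripheral subgroups are small. For a
non-uniform lattice of a rank one symmetric space, the law therefore holds for every $\mu$ exactly
when the space is real hyperbolic of dimension at most $5$, or is the complex hyperbolic plane
(Corollary \ref{lattices}). It also follows that the dimension bound of \cite{DG} for strong
stability of the Martin boundary is sharp, for every non-uniform real hyperbolic lattice.

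We deduce Theorem \ref{main} from a comparison theorem in which the measure on $P$ may have
infinite support. For a symmetric probability measure $\sigma$ on $P$, consider the condition
\begin{equation}\tag{$*$}
A(\sigma):=\sum_{j\ge0}\sqrt{\sigma^{2j}(e)}<\infty .
\end{equation}

\noindent
{\bf Theorem \ref{comparison}:} {\it Let $P\neq\Gamma$ be an amenable hyperbolically embedded
subgroup of a finitely generated group $\Gamma$, and $S\subset\Gamma\setminus P$ a finite symmetric
set such that $S\cup P$ generates $\Gamma$. There is $c=c(\Gamma,P,S)>0$ with the following
property. Let $\sigma$ be a symmetric probability measure on $P$ with generating support which
satisfies $(*)$, let $\nu$ be a symmetric probability measure with support $S$, and let
$0<\varepsilon\le c/A(\sigma)$. Put $\mu=(1-\varepsilon)\sigma+\varepsilon\nu$. Then:\\
{\bf a-} $\mu$ is convergent and spectrally degenerate along $P$;\\
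{\bf b-} there is an integer $C\ge1$ such that for all $n\ge1$,
$$C^{-1}\sigma^{2Cn}(e)\le\rho^{-2n}\mu^{2n}(e)\le C\,\sigma^{2\lfloor n/32\rfloor}(e).$$}

Putting most of the mass on one subgroup is the recipe used for free products in \cite{CG}. It
parallels the construction of convergent geometrically finite groups by Dal'bo, Otal and Peign\'e
\cite{DOP}. What we need is a substitute for the functional equations. We erase the loops made by a
trajectory in $\Gamma/P$, as in Lawler's loop-erased walk \cite{Lawler}, and we show that only
exponentially many self-avoiding words of a given length have a given endpoint. This yields an
$\ell^2$ estimate in the spirit of Haagerup's inequality \cite{Haagerup} and of its relative version
\cite{DS}, and then a closed system of inequalities between power series. No Ancona inequality is
needed.

Section \ref{s2} contains the two geometric lemmas that we use. Section \ref{s3} is devoted to the
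comparison theorem. In Section \ref{s4} we apply it to simple random walks and derive the
corollaries.

\section{Relatively hyperbolic groups}\label{s2}

\subsection{Generalities}\label{s21}

Our references are Bowditch \cite{Bowditch} and Osin \cite{Osin} for relatively hyperbolic groups,
and Dahmani, Guirardel and Osin \cite{DGO} for hyperbolically embedded subgroups.

Let $P$ be a subgroup of a finitely generated group $\Gamma$, and $X\subset\Gamma$ a symmetric set,
possibly infinite, such that $X\cup P$ generates $\Gamma$. Let $\G$ be the Cayley graph of $\Gamma$
for the alphabet $X\sqcup P$. An edge labelled by a letter of $P$ is a {\it $P$-edge}. Its endpoints
belong to a single left coset of $P$, and we say that the edge lies in this coset. The subgroup $P$
is {\it hyperbolically embedded} if $X$ can be chosen so that $\G$ is Gromov hyperbolic and, for each
$n$, only finitely many elements of $P$ can be reached from $e$ by a path of length at most $n$
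which uses no $P$-edge lying in $P$.

Each peripheral subgroup of a relatively hyperbolic group is hyperbolically embedded. A
hyperbolically embedded subgroup of $\Gamma$ is finitely generated, and one may always add finitely
many elements to $X$. For these facts see \cite[Section 4]{DGO}.

In Sections \ref{s2} and \ref{s3}, we fix a hyperbolically embedded subgroup $P\ne\Gamma$ and a
finite symmetric set $S\subset\Gamma\setminus P$ such that $S\cup P$ generates $\Gamma$. We choose
$X\supset S$.

A $P$-edge of a cycle in $\G$ is {\it isolated} if no other $P$-edge of the cycle lies in the same
coset. It is then an isolated component in the sense of \cite{DGO}. We allow $P$-edges labelled by
$e$; they can be deleted without affecting the statement below.

\begin{prop}[\cite{DGO}, Lemma 4.11, Theorem 4.24 and Proposition 4.14]\label{isolated}
There are finite symmetric sets $Y,Z\subset P$, with $e\in Z$, and an integer $K\ge1$ such that:\\
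{\bf a-} if $p_1,\dots,p_r$ label distinct isolated $P$-edges of a cycle of length $\ell$ in $\G$,
then they belong to $\langle Y\rangle$ and their word lengths satisfy
$\sum_i|p_i|_Y\le K\ell$;\\
{\bf b-} if one side of a geodesic polygon of $\G$ with at most four sides is an isolated $P$-edge,
then its label belongs to $Z$.
\end{prop}

For relatively hyperbolic groups, part a goes back to Osin \cite[Lemma 2.27]{Osin}.

\subsection{Projection onto $P$}

The next lemma is the quasi-retraction of \cite[Theorem 4.31]{DGO}, in the equivariant form that we
need.

\begin{lem}\label{projection}
There is a map $\pi:\Gamma\to P$, equal to the identity on $P$, such that $\pi(px)=p\,\pi(x)$ for
$p\in P$ and $x\in\Gamma$, and such that $\pi(x)^{-1}\pi(y)\in Z$ whenever
$x^{-1}y\in S\cup P$ and $(x,y)\notin P\times P$.
\end{lem}

\begin{proof}
For one point $x$ in each right coset of $P$, choose a shortest path in $\G$ from $P$ to $x$.
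Extend this choice to $\Gamma$ by left translation under $P$, and let $\pi(x)$ be the origin of the
chosen path. None of these paths contains a $P$-edge lying in $P$.

Let $x,y$ be as in the statement, with $\pi(x)\ne\pi(y)$. The edge from $x$ to $y$ is not a $P$-edge
lying in $P$ either. This edge, the two chosen paths and the $P$-edge from $\pi(x)$ to $\pi(y)$ form
a geodesic polygon in which the last side is isolated. Apply Proposition \ref{isolated}\,b.
\end{proof}

\subsection{Self-avoiding words}

A {\it self-avoiding word of length $k$} is a sequence $(s_1,p_1,\dots,s_k,p_k)\in(S\times P)^k$
such that the $k+1$ cosets
$$P,\quad s_1P,\quad s_1p_1s_2P,\quad\dots,\quad s_1p_1\cdots p_{k-1}s_kP$$
are pairwise distinct. Its {\it product} is $s_1p_1\cdots s_kp_k$. No bound is imposed on the $p_i$,
and the corresponding path in $\G$ may be very far from a geodesic.

\begin{lem}\label{count}
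There is $M\ge1$ such that, for all $k\ge1$ and $x\in\Gamma$, at most $M^{2k}$ self-avoiding words
of length $k$ have their product in $Px$.
\end{lem}

\begin{proof}
Fix a geodesic $\gamma$ of $\G$ from $x$ to $e$. A left coset of $P$ has diameter at most $1$ in
$\G$, so it contains at most two vertices of $\gamma$.

Take a self-avoiding word with product in $Px$, and read its formal inverse starting from $x$. We
obtain a path with successive vertices
$$x=x_1,\ y_1,\ x_2,\ y_2,\ \dots,\ x_k,\ y_k,\ x_{k+1}\in P,$$
where $x_l^{-1}y_l\in P$ and $r_l:=y_l^{-1}x_{l+1}\in S$. The cosets $C_l=x_lP$, $1\le l\le k+1$, are
pairwise distinct, and the list of vertices determines the word. We encode this list by a short
string in a finite alphabet.

Call an index $l$ {\it marked} if $C_l$ contains a vertex of $\gamma$. The indices $1$ and $k+1$ are
marked. Let $i<i'$ be consecutive marked indices, and choose vertices $u\in C_i$ and $u'\in C_{i'}$
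of $\gamma$ as close to each other as possible. The segment of $\gamma$ between $u$ and $u'$ has
exactly one vertex in each of $C_i$ and $C_{i'}$, and no vertex in $C_l$ for $i<l<i'$. So none of
its $P$-edges lies in one of the cosets $C_i,\dots,C_{i'}$.

Consider the path
$$u,\ y_i,\ x_{i+1},\ y_{i+1},\ \dots,\ y_{i'-1},\ x_{i'},\ u'.$$
It has $i'-i$ edges labelled by $S$, and exactly one $P$-edge in each of $C_i,\dots,C_{i'}$. Its
length is at most $3(i'-i)$. Closing it up with the segment of the geodesic $\gamma$ gives a cycle of
length at most $6(i'-i)$, in which these $P$-edges are isolated. By Proposition \ref{isolated}\,a, the
elements $u^{-1}y_i$ and $x_l^{-1}y_l$, $i<l<i'$, are represented by words $w_i,\dots,w_{i'-1}$ in $Y$
of total length at most $6K(i'-i)$. Attach to the pair $(i,i')$ the string
$$\iota\;w_i\,r_i\,w_{i+1}\,r_{i+1}\cdots w_{i'-1}\,r_{i'-1},$$
where $\iota\in\{1,2\}$ tells whether $u$ is the first or the second vertex of $\gamma$ in $C_i$. This
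string has length at most $(6K+2)(i'-i)$. Together with $x_i$, it determines $u$, and then
$y_i,x_{i+1},\dots,x_{i'}$.

Concatenate these strings in order. The result is a string of length at most $(6K+2)k$ in the
alphabet $Y\sqcup S\sqcup\{1,2\}$. The symbols $1,2$ show where to cut it, and since $x_1=x$ is known,
it determines all the vertices. Hence $M=(\sharp Y+\sharp S+3)^{3K+1}$ has the required property.
\end{proof}

\section{Excursions and the comparison theorem}\label{s3}

\subsection{Symmetric measures}\label{s31}

Let $\sigma$ be a symmetric probability measure on a countable group $P$. The operator
$T_\sigma\varphi=\varphi*\sigma$ on $\ell^2(P)$ is self-adjoint, and its norm is the spectral radius
of $\sigma$. The sequence
$$\alpha_j=\|\sigma^j\|_2=\sqrt{\sigma^{2j}(e)}$$
is positive, non-increasing and log-convex, with $\alpha_0=1$. If $P$ is amenable, Kesten's theorem
(see \cite[\S12]{Woess}) shows that convolution by a non-negative symmetric $\ell^1$ function has
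norm equal to its total mass. In that case $\alpha_j^{1/j}\to1$, and $1$ is in the spectrum of
$T_\sigma$.

The bounded operators on $\ell^2(P)$ which commute with left translations form a von Neumann
algebra, with faithful trace $\tau(T)=\langle T\delta_e,\delta_e\rangle$. We use two standard
properties of this trace (see \cite{FK}). First, if $0\le T'\le T''$ in this algebra, then
\begin{equation}\label{minmax}
\tau\big(\one_{[0,t]}(T'')\big)\le\tau\big(\one_{[0,t]}(T')\big)\qquad(t\ge0).
\end{equation}
Second, the norms $\tau(|T|^r)^{1/r}$ satisfy H\"older's inequality. Using the exponent $2j$ for each
factor $\sigma$ and the operator norm for the other factors, we get
\begin{equation}\label{holder}
\|W_0*\sigma*W_1*\cdots*\sigma*W_j\|_2\le\alpha_j\prod_{i=0}^j\|W_i\|_1
\qquad(W_0,\dots,W_j\in\ell^1(P)).
\end{equation}

\subsection{The comparison theorem}

We keep the notation $\Gamma,P,S$ of Section \ref{s2}. Let $M$ be the constant of Lemma \ref{count},
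and put $c=10^{-4}/(2M)$.

\begin{theo}\label{comparison}
Assume that $P$ is amenable. Let $\sigma$ be a symmetric probability measure on $P$ with generating
support, such that $A=A(\sigma)=\sum_{j\geq0}\alpha_j<\infty$. Let $\nu$ be a symmetric probability
measure with support $S$, let $0<\varepsilon\le c/A$, and let $\rho$ be the spectral radius of
$\mu=(1-\varepsilon)\sigma+\varepsilon\nu$. Then:\\
{\bf a-} $\mu$ is convergent and spectrally degenerate along $P$;\\
{\bf b-} there is an integer $C\ge1$ such that for all $n\ge1$,
$$C^{-1}\sigma^{2Cn}(e)\le\rho^{-2n}\mu^{2n}(e)\le C\,\sigma^{2\lfloor n/32\rfloor}(e).$$
\end{theo}

The constant $C$ may depend on $\mu$. The threshold for $\varepsilon$ depends on $\sigma$ only through
$A$, and this will matter in Section \ref{s4}.

\subsection{Proof of Theorem \ref{comparison}}

We first establish the system of inequalities on which the proof rests (Proposition \ref{system}).
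The argument then has four steps: the choice of two weights, the upper bound, spectral degeneracy,
and the lower bound.

Since $P$ is amenable and $\mu\ge(1-\varepsilon)\sigma$, we have $1-\varepsilon\le\rho\le1$. Therefore
$$q:=\mu/\rho=\theta\sigma+\beta\nu,\qquad\text{with }\ \tfrac12\le\theta\le1\ \text{ and }\
\beta\le2\varepsilon.$$
Put $q_n=\rho^{-n}\mu^n$ and $\kappa=2M\varepsilon$, so that
\begin{equation}\label{kappa}
\kappa A\le10^{-4}.
\end{equation}
The operator $T\varphi=\varphi*q$ on $\ell^2(\Gamma)$ has norm $1$. The sequence
$\|q_n\|_2=\sqrt{q_{2n}(e)}$ is thus non-increasing, and $\|q_n\|_2^{1/n}\to1$.

The {\it weight} of a trajectory $(x_0,\dots,x_n)$ in $\Gamma$ is $\prod_iq(x_{i-1}^{-1}x_i)$. We
consider two families of trajectories starting at $x_0=e$.

For $n\ge1$, let $D_n(x)$ be the total weight of those with $x_1,\dots,x_n\notin P$ and $x_n=x$. Put
$$h_n(x)=\sum_{p\in P}D_n(px),\qquad b_n=\|h_n\|_{\ell^2(P\backslash\Gamma)}.$$
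Thus $h_n(x)$ is the weight of the trajectories of length $n$ which start anywhere in $P$, do not
come back to $P$, and end at $x$.

For $n\ge2$ and $p\in P$, let $E_n(p)$ be the total weight of the {\it excursions}, that is, of the
trajectories with $x_1,\dots,x_{n-1}\notin P$ and $x_n=p$. Put $f_n=\sum_pE_n(p)$. The first return
kernel to $P$ is the symmetric function $\theta\sigma+\sum_nE_n$.

All these quantities are finite, being at most $\rho^{-n}$. We introduce the formal power series
$$a=\sum_{n\ge0}\|q_n\one_P\|_2\,z^{n+1},\qquad Q=\sum_{n\ge0}\|q_n\|_2\,z^{n+1},$$
$$b=\sum_{n\ge1}b_nz^n,\qquad F=\sum_{n\ge2}f_nz^n,\qquad B=\frac{\theta z}{1-F}.$$
They have non-negative coefficients and no constant term. For a series $x=\sum x_nz^n$, write
$\dot x=\sum nx_nz^n$, and let $\ll$ denote inequality coefficient by coefficient.

\begin{prop}\label{system}
We have $\theta+F(1)\le1$, and hence $B(1)\le1$. Moreover,
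\begin{align}
a&\ll2\sum_{j\ge1}\alpha_{j-1}B^j,\label{ia}\\
b&\ll\sum_{k\ge1}(\kappa a)^k,\label{ib}\\
\dot F&\ll2b^2,\label{iF}\\
Q&\ll a\,(1+b).\label{iQ}
\end{align}
\end{prop}

\begin{proof}
Convolution by $q_n\one_P$ on $\ell^2(P)$ is the compression of $T^n$, so it has norm at most $1$. By
amenability, the total mass $q_n(P)$ is at most $1$. Cutting trajectories at their visits to $P$ gives
$$\sum_{n\geq0} q_n(P)z^n=\sum_{k\ge0}(\theta z+F)^k.$$
The left side is finite for $0<z<1$, so $\theta z+F(z)<1$ there. Letting $z\to1$ gives the first
assertion.

A trajectory from $e$ to $P$ consists of some number $j\ge0$ of steps inside $P$, alternating with
$j+1$ possibly empty strings of excursions. Let $W_m$ be the sum of the products
$E_{n_1}*\cdots*E_{n_r}$ with $n_1+\dots+n_r=m$, and $W_0=\delta_e$. Then
$\sum_m\|W_m\|_1z^m=(1-F)^{-1}$, and
$$q_n\one_P=\sum_{j\ge0}\ \sum_{m_0+\dots+m_j=n-j}\theta^j\;
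W_{m_0}*\sigma*W_{m_1}*\cdots*\sigma*W_{m_j}.$$
By (\ref{holder}),
$a\ll z\sum_{j\ge0}\alpha_j(\theta z)^j(1-F)^{-j-1}=\theta^{-1}\sum_{j\ge0}\alpha_jB^{j+1}$.
This gives (\ref{ia}).

For (\ref{ib}), take a trajectory of positive weight counted by $D_n(x)$. Put $t_0=0$. As long as
$t_{i-1}<n$, let $t_i\le n$ be the time of the last visit to the coset $x_{t_{i-1}+1}P$. We reach
$t_k=n$ for some $k\geq1$. Put
$$s_i=x_{t_{i-1}}^{-1}x_{t_{i-1}+1},\qquad p_i=x_{t_{i-1}+1}^{-1}x_{t_i},\qquad n_i=t_i-t_{i-1}-1.$$
Then $p_i\in P$, and $s_i\in S$ because this step changes coset. After time $t_i$ the trajectory does
not visit $x_{t_i}P$ again, so $(s_1,p_1,\dots,s_k,p_k)$ is a self-avoiding word with product $x$. If
we forget all constraints on the pieces of length $n_i$ other than their increments $p_i$, we get
$$h_n(x)\le\sum_{k\ge1}\ \sum_{n_1+\dots+n_k=n-k}\ \sum_{(s_i,p_i)}\ \prod_{i=1}^k
\beta\,\nu(s_i)\,q_{n_i}(p_i),$$
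where the inner sum is over the self-avoiding words of length $k$ with product in $Px$. By Lemma
\ref{count} it has at most $M^{2k}$ terms, and each word contributes to only one coset $Px$. By the
Cauchy--Schwarz inequality, the norm of the inner sum in $\ell^2(P\backslash\Gamma)$ is at most
$$M^k\prod_{i=1}^k\beta\,\|\nu\|_2\,\|q_{n_i}\one_P\|_2\le\kappa^k\prod_{i=1}^k\|q_{n_i}\one_P\|_2 .$$
The triangle inequality now gives (\ref{ib}).

Let $m,m'\ge1$. Cut an excursion of length $m+m'$ at time $m$, and reverse its second part. As $q$ is
symmetric,
$$f_{m+m'}=\sum_{x\in\Gamma}D_m(x)h_{m'}(x)=\langle h_m,h_{m'}\rangle_{\ell^2(P\backslash\Gamma)}
\le b_mb_{m'}.$$
Hence $nf_n\le2(n-1)f_n\le2\sum_{m=1}^{n-1}b_mb_{n-m}$ for $n\ge2$, which is (\ref{iF}).

Finally, cutting at the last visit to $P$ gives $q_n=q_n\one_P+\sum_{m<n}(q_m\one_P)*D_{n-m}$. For
$\varphi\in\ell^2(P)$, Young's inequality shows that the restriction of $\varphi*D_l$ to a coset $Px$
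has $\ell^2$ norm at most $\|\varphi\|_2\,h_l(x)$. So $\|\varphi*D_l\|_2\le\|\varphi\|_2\,b_l$, and
(\ref{iQ}) follows.
\end{proof}

\step{First step: two weights.}
We will solve this system in weighted convolution algebras, a classical method of renewal theory
\cite{CNW}. We know nothing about the regularity of $(\alpha_j)$ beyond log-convexity, so the weights
are obtained by averaging.

Put $\bar\alpha_j=(\alpha_j+2^{-j})/2$. This sequence is decreasing and log-convex, with
$\bar\alpha_0=1$, $\bar\alpha_1\ge1/4$ and $\sum_j\bar\alpha_j\le2A$. In particular
$\bar\alpha_{j-1}\le4\bar\alpha_j$, and (\ref{ia}) gives
\begin{equation}\label{iabis}
a\ll16\sum_{j\ge1}\bar\alpha_jB^j.
\end{equation}
Let $\Lambda$ be the piecewise affine function on $[0,\infty)$ with $\Lambda(j)=-\log\bar\alpha_j$. It
is concave and increasing, it vanishes at $0$, and its slopes are at most $\log4$. Define
$$\Psi(t)=\frac1{\log8}\int_{1/16}^{1/2}\Lambda(ut)\,\frac{du}u,\qquad
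\lambda(t)=\Psi'(t)=\frac{\Lambda(t/2)-\Lambda(t/16)}{t\log8}\quad(t>0).$$
The function $\Psi$ is concave and increasing, so $\lambda$ is positive and non-increasing. Also
$\Lambda(t/16)\le\Psi(t)\le\Lambda(t/2)$. Our weights are
$$\Omega(t)=\exp\Psi(t),\qquad\omega(t)=\exp(t\lambda(t)),\qquad\omega(0)=1.$$
Since $\lambda$ is non-increasing, for integers $m\ge n\ge0$ we have
\begin{equation}\label{submult}
\omega(m+n)\le\omega(m)\,\omega(n),\qquad\Omega(m+n)\le\Omega(m)\,\omega(n).
\end{equation}
The bound on the slopes of $\Lambda$ gives $\omega(1)\le\exp(7/24)<1.4$ and $\Omega(1)\le2$. As
$\log8>2$, we have $\bar\alpha_j\,\omega(j)^2\le\exp(-\Lambda(j/16))\le\bar\alpha_{\lfloor j/16\rfloor}$.
Therefore
\begin{equation}\label{sums}
\sum_{j\ge1}\bar\alpha_j\,\omega(j)^2\le32A,\qquad\text{and also}\qquad\bar\alpha_j\,\Omega(2j)\le1.
\end{equation}

For a series $x$ with non-negative coefficients and an integer $N\ge0$, put
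$$|x|_N=\sum_{n\le N}x_n\,\omega(n),\qquad[x]_N=\sum_{n\le N}x_n\,\Omega(n).$$
By (\ref{submult}), for $k\geq1$,
\begin{equation}\label{leibniz}
|xy|_N\le|x|_N|y|_N,\quad[xy]_N\le[x]_N|y|_N+|x|_N[y]_N,\quad[x^k]_N\le k\,|x|_N^{k-1}[x]_N.
\end{equation}
For the powers of $B$ we need a better estimate.

\begin{lem}\label{powers}
If $|\dot B|_N\le2$, then for all $j\ge1$,
$$|B^j|_N\le\omega(j)^2\qquad\text{and}\qquad[B^j]_N\le\Omega(2j)+\tfrac12\,\omega(j)^2\,[\dot B]_N.$$
\end{lem}

\begin{proof}
For $t,J\ge1$ put $g_J(t)=\exp\big(t\lambda(\max(t,J))\big)$. The inequality $\exp u\le1+u\exp u$ gives
$g_J(t)\le1+\lambda(J)\,t\,\omega(t)$. Since $B(1)\le1$, it follows that
\begin{equation}\label{tilt}
\sum_{t=1}^NB_t\,g_J(t)\le1+2\lambda(J)\le\exp(2\lambda(J)).
\end{equation}
The coefficient of $z^n$ in $B^j$ is the sum of the products $B_{t_1}\cdots B_{t_j}$, with $t_i\ge1$
and $\sum t_i=n$. For such a tuple $n\ge\max(t_i,j)$, so $\omega(n)\le\prod_ig_j(t_i)$. By
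(\ref{tilt}), $|B^j|_N\le\exp(2j\lambda(j))=\omega(j)^2$.

For the second estimate take $J=2j$, and separate two kinds of tuples. If all the $t_i$ are at most
$J$, concavity of $\Psi$ gives
$$\Omega(n)\le\Omega(J)\exp\big(\lambda(J)(n-J)\big)=\Omega(J)\exp(-2j\lambda(J))\prod_ig_J(t_i).$$
By (\ref{tilt}), these tuples contribute at most $\Omega(2j)$ to $[B^j]_N$. Otherwise let $t_l>J$ be a
largest entry. Then
$$\Omega(n)\le\Omega(t_l)\prod_{i\ne l}\exp(t_i\lambda(t_l))\le\Omega(t_l)\prod_{i\ne l}g_J(t_i).$$
There are $j$ choices for $l$, so these tuples contribute at most
$$j\,\exp(2j\lambda(2j))\sum_{2j<t\le N}B_t\,\Omega(t)\le\tfrac12\,\omega(j)^2\,[\dot B]_N.$$
Adding the two contributions proves the lemma.
\end{proof}

\step{Second step: the upper bound.}
Since $F\ll\dot F$ and $\theta\le1$,
\begin{equation}\label{iB}
\dot B=\frac{\theta z}{1-F}+\frac{\theta z\dot F}{(1-F)^2}\ll\frac z{(1-\dot F)^2}.
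\end{equation}
We claim that for every $N$,
\begin{equation}\label{apriori}
|a|_N\le512A,\qquad|b|_N\le\tfrac19,\qquad|\dot F|_{N+1}\le\tfrac1{40},\qquad|\dot B|_{N+1}\le2.
\end{equation}
The first inequality holds for $N=0$. Suppose that it holds for some $N$. Then $\kappa|a|_N\le1/10$ by
(\ref{kappa}), and (\ref{ib}) gives $|b|_N\le1/9$. As $b$ has no constant term, the coefficients of
$b^2$ up to degree $N+1$ involve only $b_1,\dots,b_N$. So (\ref{iF}) gives
$|\dot F|_{N+1}\le2|b|_N^2\le1/40$, and (\ref{iB}) gives $|\dot B|_{N+1}\le1.4\,(40/39)^2\le2$. Lemma
\ref{powers}, (\ref{iabis}) and (\ref{sums}) then give $|a|_{N+1}\le16\cdot32A$. The claim follows by
induction.

Since $\omega\ge1$, (\ref{apriori}) and (\ref{iQ}) show that $\sum_n\|q_n\|_2<\infty$. Hence
$$\sum_{n\ge0}(n+1)\,q_n(e)=\Big\|\sum_{n\ge0}q_n\Big\|_2^2<\infty,$$
and $\mu$ is convergent.

We now use the weight $\Omega$. Applying (\ref{leibniz}) and (\ref{apriori}) to (\ref{ib}), (\ref{iF})
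and (\ref{iB}) in turn, we find
\begin{align*}
[b]_N&\le(10/9)^2\,\kappa[a]_N\le2\kappa[a]_N,\\
[\dot F]_N&\le4\,|b|_N[b]_N\le\kappa[a]_N,\\
[\dot B]_N&\le2\,(40/39)^2+1.4\,\big(1+2\,(40/39)^3\,[\dot F]_N\big)\le4+5\kappa[a]_N.
\end{align*}
Only the terms $j\le N$ of (\ref{iabis}) contribute to $[a]_N$. By Lemma \ref{powers} and (\ref{sums}),
$$[a]_N\le16N+256A\,[\dot B]_N\le16N+1024A+1280\,\kappa A\,[a]_N.$$
The number $[a]_N$ is finite, and $1280\,\kappa A\le1/2$. Thus $[a]_N\le32N+2048A$, and by (\ref{iQ}),
$$[Q]_N\le[a]_N+[a]_N|b|_N+|a|_N[b]_N\le2[a]_N\le64N+4096A.$$
On the other hand, $\|q_m\|_2$ is non-increasing and $\Omega$ is increasing. Keeping only the indices
$n/2\le m\le n$, we get
$$[Q]_{n+1}\ge\frac{n+1}2\,\|q_n\|_2\,\Omega(n/2).$$
Since $\Omega(n/2)\ge\exp\Lambda(n/32)$, we conclude that
$\|q_n\|_2\le10^4A\,\bar\alpha_{\lfloor n/32\rfloor}$. The ratio $\bar\alpha_j/\alpha_j$ is bounded,
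because $\alpha_j^{1/j}\to1$. Squaring gives the upper bound in part b.

\step{Third step: spectral degeneracy.}
We show that
\begin{equation}\label{degenerate}
\theta+F(1)=1.
\end{equation}
If not, we can choose $r>1$ with $\theta r+F(1)+\log r\le1$. For a series $x$, put
$x^{(N)}=\sum_{n\le N}x_nr^n$. We claim that $a^{(N)}\le2A$ and $b^{(N)}\le1/9$ for all $N$.

We have $a^{(0)}=0$. If $a^{(N)}\le2A$, then (\ref{ib}) and (\ref{iF}) give, as before,
$b^{(N)}\le1/9$ and $\dot F^{(N+1)}\le1$. From $r^n\le1+nr^n\log r$ we obtain
$$F^{(N+1)}\le F(1)+\log r\le1-\theta r.$$
Hence $B^{(N+1)}\le1$, and (\ref{ia}) gives $a^{(N+1)}\le2A$. This proves the claim.

By (\ref{iQ}), it follows that $Q(r)<\infty$. This contradicts $\|q_n\|_2^{1/n}\to1$, so
(\ref{degenerate}) holds. The first return kernel is therefore a symmetric probability measure on the
amenable group $P$, and its spectral radius is $1$. Part a is proved.

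\step{Fourth step: the lower bound.}
We use a ground state transform to carry test functions from $P$ to $\Gamma$. We then compare spectral
measures through the trace, in the manner of Pittet and Saloff-Coste \cite{PSC}.

Put $h=\one_P+\sum_{n\ge1}h_n$. This function is invariant under left translation by $P$, and equals
$1$ on $P$. By (\ref{apriori}),
$$H^2:=\|h\|^2_{\ell^2(P\backslash\Gamma)}\le1+b(1)^2\le2.$$
Outside $P$ we have $\one_P*q=h_1$ and $h_n*q=h_{n+1}$. On $P$ we have $\one_P*q=\theta$ and
$h_n*q=f_{n+1}$. So (\ref{degenerate}) shows that $h*q=h$ everywhere.

We work with real functions, and view $\ell^2(P)$ as a subspace of $\ell^2(\Gamma)$. Let $\pi$ be the
map of Lemma \ref{projection}, and put $U\varphi=h\cdot(\varphi\circ\pi)$ for $\varphi\in\ell^2(P)$.
Then $U\varphi=\varphi$ on $P$, and $\|U\varphi\|_2=H\|\varphi\|_2$ by equivariance of $\pi$. As $q$ is
symmetric and $h*q=h$, expanding the square gives
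$$\langle U\varphi,(1-T)U\varphi\rangle=\frac12\sum_{x,y\in\Gamma}q(x^{-1}y)\,h(x)h(y)\,
\big(\varphi(\pi(x))-\varphi(\pi(y))\big)^2 .$$
The pairs in $P\times P$ contribute $\theta\langle\varphi,(1-T_\sigma)\varphi\rangle$. Group the other
pairs with $q(x^{-1}y)>0$ into orbits of the diagonal left action of $P$. The orbit of $(x,y)$
contributes
$$\tfrac12\,q(x^{-1}y)\,h(x)h(y)\,\|\varphi-\varphi(\cdot\,\zeta)\|_2^2,\qquad
\zeta=\pi(x)^{-1}\pi(y)\in Z.$$
The sum of $q(x^{-1}y)h(x)h(y)$ over all orbits is at most $H^2$. The set $Z$ is finite, and each of
its elements is a product of elements of the support of $\sigma$. By the triangle inequality,
$\|\varphi-\varphi(\cdot\,\zeta)\|_2^2$ is thus at most a constant times
$\langle\varphi,(1-T_\sigma)\varphi\rangle$. Consequently there is an integer $L\ge1$ such that
\begin{equation}\label{energy}
\langle U\varphi,(1-T)U\varphi\rangle\le L\,\langle\varphi,(1-T_\sigma)\varphi\rangle
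\qquad(\varphi\in\ell^2(P)).
\end{equation}

Fix $t>0$, and consider the spectral projections $\Pi=\one_{[0,t]}(1-T_\sigma)$ of $\ell^2(P)$ and
$\Pi'=\one_{[0,4Lt]}(1-T)$ of $\ell^2(\Gamma)$. If $\Pi\varphi=\varphi$, then (\ref{energy}) and the
positivity of $1-T$ give $\|(1-\Pi')U\varphi\|_2\le\|\varphi\|_2/2$. So
$$\|\varphi\|_2^2=\langle\varphi,U\varphi\rangle\le H\,\|\Pi'\varphi\|_2\|\varphi\|_2
+\tfrac12\|\varphi\|_2^2,$$
and $\|\Pi'\varphi\|_2^2\ge\|\varphi\|_2^2/8$. Let $\Pi''$ be the compression of $\Pi'$ to $\ell^2(P)$.
It is a positive operator which commutes with left translations, and we have just shown that
$\Pi\,\Pi''\,\Pi\ge\Pi/8$. Hence $\tau(\Pi'')\ge\tau(\Pi\,\Pi''\,\Pi)\ge\tau(\Pi)/8$. If $\eta_\Gamma$
and $\eta_P$ denote the spectral measures of $1-T$ and $1-T_\sigma$ at $\delta_e$, this reads
$$\eta_\Gamma([0,4Lt])\ge\tfrac18\,\eta_P([0,t])\qquad(t>0).$$

Put $t_*=1/(8L)$ and $k=16Ln$. For $0\le t\le t_*$ we have $1-4Lt\ge\exp(-8Lt)\ge(1-t)^{8L}$. The
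integrands below being non-increasing in $t$,
\begin{align*}
q_{2n}(e)&\ge\int(1-t)_+^{2n}\,d\eta_\Gamma\ \ge\ \frac18\int(1-4Lt)_+^{2n}\,d\eta_P\\
&\ge\frac18\int_{[0,t_*]}(1-t)^k\,d\eta_P\ \ge\ \frac{\eta_P([0,t_*])}8\int(1-t)_+^k\,d\eta_P.
\end{align*}
Here $\eta_P([0,t_*])>0$, because $1$ is in the spectrum of $T_\sigma$ and $\tau$ is faithful. Finally,
$k+1$ is odd and $\int(1-t)^{k+1}d\eta_P=\sigma^{k+1}(e)\ge0$. Therefore
$$\sigma^{18Ln}(e)\le\sigma^{k+2}(e)\le\int|1-t|^{k+1}\,d\eta_P\le2\int(1-t)_+^{k}\,d\eta_P.$$
This gives the lower bound in part b, and completes the proof of Theorem \ref{comparison}.
\hfill$\square$

\section{Return probabilities}\label{s4}

\subsection{Uniform measures on balls}

We recall two classical consequences of theorems of Gromov and Varopoulos (see
\cite[\S\S3, 14 and 15]{Woess}). Let $\sigma$ be a finitely supported symmetric probability measure
whose support generates a group $P$. If $P$ has polynomial growth of degree $d$, then
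$\sigma^{2n}(e)\asymp n^{-d/2}$. If $P$ is not small, then $\sigma^{2n}(e)=O(n^{-5/2})$. So condition
$(*)$ holds for such a measure exactly when $P$ is not small.

To obtain simple random walks, we need this condition to hold uniformly over balls. Fix a finite
symmetric generating set $V\not\ni e$ of $P$. Let $V_N=\{p\in P:\ 1\le|p|_V\le N\}$, and let $\sigma_N$
be the uniform probability measure on $V_N$.

\begin{lem}\label{balls}
If $P$ is not small, then $\sup_{N\ge2}A(\sigma_N)<\infty$.
\end{lem}

\begin{proof}
Let $R_p\varphi=\varphi(\cdot\,p)$ be the right regular representation. If $v\in V$ and
$p\in V_{N-1}\setminus\{v^{-1}\}$, then $vp\in V_N$ and, for either sign,
$$\varphi-R_v\varphi=(\varphi\pm R_{vp}\varphi)-R_v(\varphi\pm R_p\varphi).$$
Taking squared norms and summing over $p$ gives
$$(\sharp V_{N-1}-1)\,\|\varphi-R_v\varphi\|_2^2\le4\sum_{p\in V_N}\|\varphi\pm R_p\varphi\|_2^2
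=8\,\sharp V_N\,\langle\varphi,(1\pm T_{\sigma_N})\varphi\rangle.$$
The ratio $\sharp V_N/(\sharp V_{N-1}-1)$ is bounded for $N\ge2$. So there is $c_1>0$, independent of
$N$, such that $1\pm T_{\sigma_N}\ge c_1(1-T_{\sigma_1})$.

The bound $\sigma_1^{2n}(e)=O(n^{-5/2})$, used with $n=\lfloor1/t\rfloor$, shows that
$\tau(\one_{[0,t]}(1-T_{\sigma_1}))=O(t^{5/2})$. By (\ref{minmax}), the spectral measure of
$T_{\sigma_N}$ gives mass $O(t^{5/2})$ to the set $\{s:\ |s|\ge1-t\}$, uniformly in $N$. Integrating
$s^{2j}$, we get $\sigma_N^{2j}(e)=O(j^{-5/2})$ uniformly in $N$. Since $\sum j^{-5/4}<\infty$, the
lemma follows.
\end{proof}

\subsection{Failure of the $n^{-3/2}$ law}

\begin{theo}\label{main}
Let $\Gamma$ be a group with a finite symmetric generating set $S_0\not\ni e$. Let $P\ne\Gamma$ be an
amenable hyperbolically embedded subgroup which is not small. For all sufficiently large $N$, the
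uniform probability measure $\mu$ on $S_0\cup V_N$ is convergent, it is spectrally degenerate along
$P$, and
$$\rho^{-2n}\mu^{2n}(e)\simeq\Phi_P(n).$$
In particular, if $P$ has polynomial growth of degree $d\geq5$, then
$\mu^{2n}(e)\asymp\rho^{2n}n^{-d/2}$.
\end{theo}

\begin{proof}
Put $S=S_0\setminus P$, and let $\nu$ be the uniform measure on $S$. For large $N$ we have
$S_0\cup V_N=S\sqcup V_N$, so that
$$\mu=(1-\varepsilon_N)\,\sigma_N+\varepsilon_N\,\nu,\qquad
\varepsilon_N=\frac{\sharp S}{\sharp S+\sharp V_N}.$$
By Lemma \ref{balls}, $\varepsilon_NA(\sigma_N)\to0$. Theorem \ref{comparison} therefore applies for
large $N$. It remains to recall that, for each fixed $N$, we have $\sigma_N^{2n}(e)\simeq\Phi_P(n)$ by
\cite{PSC}.
\end{proof}

In the next three statements, a {\it walk} means a finitely supported symmetric probability measure
whose support generates $\Gamma$.

\begin{corol}\label{dichotomy}
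Let $\Gamma$ be a finitely generated non-elementary relatively hyperbolic group with amenable
peripheral subgroups. The following are equivalent:\\
{\bf a-} all peripheral subgroups have polynomial growth of degree at most $4$;\\
{\bf b-} no walk is spectrally degenerate along a peripheral subgroup;\\
{\bf c-} every walk satisfies $\mu^{2n}(e)\sim C_\mu\,\rho^{2n}n^{-3/2}$ for some $C_\mu>0$;\\
{\bf d-} every walk is divergent.
\end{corol}

\begin{proof}
The implication a $\Rightarrow$ b is due to Dor-On, Dussaule and Gekhtman \cite[Section 4]{DDG}, and
b $\Rightarrow$ c is Dussaule's theorem \cite[Theorem 1.1]{Dussaule}. The implication c $\Rightarrow$ d
holds because $\sum n^{-1/2}=\infty$. Theorem \ref{main} gives d $\Rightarrow$ a.
\end{proof}

A non-uniform lattice in the isometry group of a rank one symmetric space of non-compact type is
hyperbolic relative to its maximal parabolic subgroups \cite{Bowditch}. These are virtually nilpotent.
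Their degree of growth is $d=m-1$, $2m$ or $4m+2$ for the hyperbolic space of dimension $m\ge2$ over
the reals, the complex numbers or the quaternions, and $d=22$ for the octonionic hyperbolic plane.

\begin{corol}\label{lattices}
Let $\Gamma$ be such a lattice.\\
{\bf a-} If the space is real hyperbolic of dimension at most $5$, or is the complex hyperbolic plane,
then every walk satisfies $\mu^{2n}(e)\sim C_\mu\,\rho^{2n}n^{-3/2}$.\\
{\bf b-} In all other cases, $\Gamma$ has a simple random walk with
$\mu^{2n}(e)\asymp\rho^{2n}n^{-d/2}$. In real hyperbolic space of dimension $m\ge6$, this walk
satisfies $\mu^n(e)\sim C_\mu\,\rho^nn^{-(m-1)/2}$.
\end{corol}

\begin{proof}
Part a is the known implication a $\Rightarrow$ c of Corollary \ref{dichotomy}. The first assertion of
part b is Theorem \ref{main}. In the real case the peripheral subgroups are virtually abelian. Our walk
is convergent, and it is aperiodic because its Cayley graph contains a triangle when $N\ge2$. For such
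walks, the main theorem of \cite{DPT1} gives $\mu^n(e)\sim C_\mu\rho^nn^{-d'/2}$, where $d'$ is the
least rank of a peripheral subgroup along which the walk is degenerate. Here $d'=m-1$.
\end{proof}

Following \cite{DG}, call the Martin boundary {\it strongly stable} if it is stable in the sense of
Picardello and Woess and the Martin compactifications of $r\mu$, $0<r\le1/\rho$, all coincide. When the
peripheral subgroups are virtually abelian, Dussaule and Gekhtman \cite[\S1.2]{DG} identify these
compactifications. For $r<1/\rho$, each parabolic point of rank $d$ in the Bowditch boundary is replaced
by a sphere of dimension $d-1$. For $r=1/\rho$, this is done only at the parabolic points along whose
stabilizer the walk is not degenerate. They also prove strong stability for non-degenerate walks. With
Theorem \ref{main} and Corollary \ref{dichotomy}, their results give:

\begin{corol}\label{martin}
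Let $\Gamma$ be a finitely generated non-elementary relatively hyperbolic group with virtually abelian
peripheral subgroups. The Martin boundary of every walk is strongly stable if and only if all
peripheral subgroups have rank at most $4$. For a non-uniform lattice of the real hyperbolic space of
dimension $m$, this happens if and only if $m\le5$.
\end{corol}

If infinite support is allowed, condition $(*)$ can be met on a virtually cyclic subgroup. Theorem
\ref{comparison} then applies to all finitely generated acylindrically hyperbolic groups, such as
mapping class groups of closed surfaces of genus at least $2$.

\begin{corol}\label{acylindrical}
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group. For every real $\xi>2$ there is a
symmetric probability measure $\mu$ with generating support such that
$\mu^{2n}(e)\asymp\rho^{2n}n^{-\xi}$.
\end{corol}

\begin{proof}
The group $\Gamma$ has a proper, infinite, virtually cyclic, hyperbolically embedded subgroup $P$
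\cite{DGO,Osin2}. Let $\sigma_0$ be a finitely supported symmetric probability measure generating $P$,
with $\sigma_0(e)\ge1/2$. The spectral measure of $1-T_{\sigma_0}$ is carried by $[0,1]$, and it gives
mass $\asymp t^{1/2}$ to $[0,t]$ for small $t$, because $\sigma_0^{2n}(e)\asymp n^{-1/2}$.

Put $s=1/(2\xi)$ and write $1-(1-z)^s=\sum_{k\ge1}c_kz^k$. The $c_k$ are positive and have sum $1$. The
probability measure $\sigma=\sum_kc_k\sigma_0^k$ satisfies $1-T_\sigma=(1-T_{\sigma_0})^s$. The spectral
measure of $1-T_\sigma$ is thus carried by $[0,1]$ and gives mass $\asymp t^\xi$ to $[0,t]$. Hence
$\sigma^{2n}(e)\asymp n^{-\xi}$, condition $(*)$ holds, and Theorem \ref{comparison} applies.
\end{proof}

\end{document}
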